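\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\rg}{\operatorname{rg}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[ODE blowup above the stable manifold]{ODE blowup above the stable manifold for the supercritical cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The focusing cubic wave equation in dimensions $d\ge5$ has an explicit self-similar solution $u^*$. Glogi\'c and Sch\"orkhuber proved that it is co-dimension one stable for $d=7$, and it is conjectured to separate ODE blowup from dispersion. We prove the blowup half of this conjecture near $u^*$, for every $d\ge5$ and without symmetry assumptions. Data on a Lipschitz hypersurface blow up via $u^*$, and all nearby data above it undergo ODE blowup, at a time that obeys a critical scaling law. For large $d$ we also prove that data below the hypersurface stay smooth in the closed backward light cone. The main tool is a family of cones of Stieltjes functions that is preserved by multiplication and by the inverse of the wave operator.
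\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of
\begin{equation}\label{NLW}
(\partial_t^2-\Delta_x)u=u^3,\qquad x\in\R^d,\quad d\ge5 .
\end{equation}
The scaling $u\mapsto\mu u(\mu t,\mu x)$ has critical Sobolev exponent $\frac d2-1>1$, so the problem is energy supercritical. The simplest singular solution is the ODE blowup $\sqrt2/(T-t)$, which is stable \cite{Ost}. Glogi\'c and Sch\"orkhuber \cite{GS} discovered a second one,
\begin{equation}\label{ustar}
u^*(s,y)=\frac1s\,U\Big(\frac{|y|^2}{s^2}\Big),\qquad U(z)=\frac{\sqrt{8b(b+1)}}{b+z},\qquad b=\frac{d-4}3,
\end{equation}
where $s=T-t$ and $y=x$. For $d=7$ they constructed a co-dimension one family of data that blow up via $u^*$. Their theorem does not cover data off this family. On the basis of numerics, these are conjectured to undergo ODE blowup on one side and to disperse on the other \cite{GMS,KL}. Such solutions leave every small neighborhood of $u^*$, so perturbation theory alone cannot decide the question. We settle the blowup side in all supercritical dimensions.

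\subsection{The main result}
For $p=(T,x_0,a)\in\R\times\R^d\times\R^d$, let $(s,y)=\Lambda_p(t,x)$ be the image of $(T-t,x-x_0)$ under the successive boosts along the coordinate axes with rapidities $a^1,\dots,a^d$. Put $p_0=(1,0,0)$ and
\[
u^*_p=u^*\circ\Lambda_p,\qquad
u^{\rm ode}_{T,x_0,\beta}(t,x)=\frac{\sqrt{2(1-|\beta|^2)}}{T-t+\beta\cdot(x-x_0)},\quad |\beta|<1 .
\]
We write $u[t]=(u(t,\cdot),\partial_tu(t,\cdot))$ and $\mc C_{T,x_0}=\{0\le t<T,\ |x-x_0|\le T-t\}$. Fix an integer $m>d/2$ and let $\mc Y=H^m\times H^{m-1}(\B^d_2)$. Given $\omega>0$, we say that a solution $u$ \emph{blows up at $(T,x_0)$ via $w$} if $u\in C^\infty(\mc C_{T,x_0})$ and $\phi=u-w$ satisfies
\begin{equation}\label{conv}
\big\|\big(\sigma\phi(T-\sigma,x_0+\sigma\,\cdot),\ \sigma^2\partial_t\phi(T-\sigma,x_0+\sigma\,\cdot)\big)\big\|_{H^m\times H^{m-1}(\B^d)}\le C_u\sigma^\omega,\qquad 0<\sigma\le T .
\end{equation}

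\begin{theorem}\label{main}
Let $d\ge5$. There exist $\la^*>2$, a pair $\mb h$ of smooth radial functions on $\R^d$, and $\delta_0,\omega>0$ with the following property. To each real $\mb v\in C^\infty(\overline{\B^d_2})^2$ with $\|\mb v\|_{\mc Y}\le\delta_0$ one can assign $\alpha_*\in\R$ and $p=(T,x_0,a)$, Lipschitz continuous with respect to $\mc Y$ and equal to $0$ and $p_0$ for $\mb v=0$, such that the solution of Eq.~\eqref{NLW} with
\begin{equation}\label{data}
u[0]=u^*_{p_0}[0]+\mb v+\alpha\mb h,\qquad |\alpha-\alpha_*|\le\delta_0,
\end{equation}
behaves as follows.
\begin{enumerate}
\item[(i)] If $\alpha=\alpha_*$, then $u$ blows up at $(T,x_0)$ via $u^*_p$.
\item[(ii)] If $\alpha>\alpha_*$, then $u$ blows up at an interior point $(T',x')$ of $\mc C_{T,x_0}$ via $u^{\rm ode}_{T',x',\beta}$, for some $\beta$. There is a constant $c(\mb v)>0$ such that
\[
T-T'=\big(c(\mb v)+o(1)\big)(\alpha-\alpha_*)^{1/\la^*}\qquad\text{as }\alpha\downarrow\alpha_* .
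\]
\item[(iii)] If $\alpha<\alpha_*$ and $d\ge d_0$, where $d_0$ is an absolute constant, then $u$ is smooth on the closed cone $\overline{\mc C_{T,x_0}}$, and the maximum of $|u|$ there is comparable to $|\alpha-\alpha_*|^{-1/\la^*}$.
\end{enumerate}
\end{theorem}

We comment on the statement.

\medskip\noindent{\it 1. Relation to \cite{GS}.} For $d=7$ one has $\la^*=3$ and $\mb h=((1+|x|^2)^{-2},4(1+|x|^2)^{-3})$. Part (i) with $m=4$ then contains Theorem 1.1 of \cite{GS}. Our main contribution is part (ii), which is new for $d=7$ as well. We prove (i) in all dimensions because (ii) is built on it.

\medskip\noindent{\it 2. The two sides.} When $\mb v$ runs through a complement of $\mb h$, the graph of $\alpha_*$ is a Lipschitz hypersurface. It cuts a full $\mc Y$-neighborhood of $u^*_{p_0}[0]$, within the smooth data, into two open sets. In particular, every datum in (i) is a limit of data with stable ODE blowup.

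\medskip\noindent{\it 3. What remains open.} We do not determine the behavior for $\alpha<\alpha_*$ when $5\le d<d_0$, and our $d_0$ is not explicit. The proof gives (iii) in any dimension in which the single radial solution $u^-$ below is smooth on the closed cone. We make no claim about dispersion beyond the cone.

\subsection{Dynamical system formulation in adapted coordinates}
To a function $u(s,y)$ on the cone $|y|\le s$ we attach the orbit
\begin{equation}\label{sim}
\Psi(\tau)(\xi)=\big(s\,u(s,s\xi),\,-s^2(\partial_su)(s,s\xi)\big),\qquad s=e^{-\tau},\quad \xi\in\B^d .
\end{equation}
Then $u^*$ becomes an equilibrium $\Psi^*$. The number $\la^*$ is the largest eigenvalue of the linearization at $\Psi^*$, with eigenfunction $\mb h$. Solutions with $\alpha\ne\alpha_*$ follow one of two orbits that leave $\Psi^*$ in the directions $\pm\mb h$. The next two propositions describe where these orbits end.

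\begin{proposition}\label{plus}
Let $d\ge5$. There are $s_+\in(0,\infty)$ and radial analytic solutions $u^\pm$ of Eq.~\eqref{NLW} on $(s_+,\infty)\times\R^d$ whose orbits satisfy
\begin{equation}\label{ancient}
\Psi^\pm(\tau)=\Psi^*\pm e^{\la^*\tau}\mb h+O(e^{2\la^*\tau}),\qquad\tau\to-\infty,
\end{equation}
in every Sobolev norm on $\B^d$. Moreover, as $\eta\downarrow0$,
\begin{equation}\label{odelimit}
\eta\,u^+(s_++\eta s,\eta y)\to\sqrt2/s\qquad\text{in }C^\infty_{\rm loc}((0,\infty)\times\R^d).
\end{equation}
\end{proposition}

\begin{proposition}\label{minus}
There is $d_0$ such that for $d\ge d_0$ the restriction of $u^-$ to $\{|y|\le s,\ s>s_+\}$ extends to a smooth solution on the closed cone $\{|y|\le s\}$.
\end{proposition}

\subsection{Discussion of related results}
The closest work is \cite{GS}. An analogue for the quadratic equation in $d=9$ is proved in \cite{CGS}, and a radial version for that equation reaching beyond the light cone in \cite{CDGMS}. Forward stability of self-similar solutions of Eq.~\eqref{NLW} is studied in \cite{SSW}. In all these papers the solution stays near the self-similar one. The same holds for the stability theory of ODE blowup, see \cite{DS,Ost,KL}. We use Ostermann's theorem \cite{Ost} in the last step of our proof.

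Self-similar thresholds for supercritical wave equations were observed numerically in \cite{BCT}, and for $u^*$ by Glogi\'c, Maliborski and Sch\"orkhuber \cite{GMS}. Kadar and Li \cite{KL} state the threshold property of $u^*$ as a conjecture. The exponent $1/\la^*$ is the one predicted by the usual heuristics for critical collapse \cite{GM}. Rigorous threshold theorems exist for the energy critical wave equation \cite{KNS}, where the conserved energy is available, and for supercritical heat equations \cite{MM}, where comparison principles are. Here the energy is too weak, and the fundamental solution of the wave equation is not positive.

\subsection{Overview of the paper}
Sections \ref{S2} and \ref{S3} set up the linear evolution in the framework of \cite{DS,GS}. In Section \ref{S4} we reduce the mode equation to a three-term recurrence, following \cite{CDG,GS}. We treat the recurrence by an invariant half-plane for angular momenta $\ell\ge2$ and by rational Pick functions for $\ell=0,1$. This needs no approximate solutions and no numerical input.

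The central observation is Lemma \ref{positive}. Consider positive superpositions of the functions $s(s^2+\theta|y|^2)^{-k}$ with $0\le\theta\le1/b$ and $k\ge1$. This class contains $u^*$, and it is preserved by $u\mapsto(\partial_s^2-\Delta)^{-1}u^3$. This produces $\la^*$ and $\mb h$, and the spectral picture is completed in Section \ref{S5}. In Section \ref{S6} we construct $u^+$ in the same class. For such functions $\Delta u$ is controlled at $y=0$ by $u$ and its \emph{first} time derivative. The Laplacian is therefore negligible at a singularity with $s>0$, and ODE blowup follows. Section \ref{S7} transfers this to general data.

\subsection{Notation and conventions}
We put $B=b+1$, so that $d=3b+4$ and $b\ge\frac13$. The ball of radius $R$ about $0$ is $\B^d_R$, and $\B^d=\B^d_1$. The norm of $\mc H^j=H^j\times H^{j-1}(\B^d)$ is $\|\cdot\|_j$, and $\|\cdot\|=\|\cdot\|_m$. Implicit constants may depend on $d$ and $m$, except in the proof of Proposition \ref{minus}. The results that we quote are stated in Appendix \ref{App}.

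\section{Evolution equation for the perturbation}\label{S2}

Let $V=3U^2=24bB(b+z)^{-2}$. For $\Phi=\Psi-\Psi^*$, Eq.~\eqref{NLW} becomes
\begin{equation}\label{evol}
\partial_\tau\Phi=\mb L_0\Phi+\mb N(\Phi),\qquad \mb L_0=\mb L+\mb L',
\end{equation}
where, with $U$ and $V$ evaluated at $z=|\xi|^2$,
\[
\mb L\mb f=\begin{pmatrix}f_2-\xi\cdot\nabla f_1-f_1\\ \Delta f_1-\xi\cdot\nabla f_2-2f_2\end{pmatrix},\qquad
\mb L'\mb f=\begin{pmatrix}0\\Vf_1\end{pmatrix},\qquad
\mb N(\mb f)=\begin{pmatrix}0\\3Uf_1^2+f_1^3\end{pmatrix}.
\]
Since $m>d/2$, multiplication maps $H^m\times H^{m-1}$ to $H^{m-1}$. So $\mb N$ is a continuous polynomial on $\mc H^m$, and on bounded subsets of $\mc H^m$
\begin{equation}\label{Nest}
\|\mb N(\mb f)-\mb N(\mb g)\|\lesssim(\|\mb f\|+\|\mb g\|)\,\|\mb f-\mb g\|_{m-1}.
\end{equation}
Let $Y$ be a homogeneous harmonic polynomial of degree $\ell$, and put $\nu=\la+\ell$ and $\xi=y/s$. Then
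\begin{gather*}
(\partial_s^2-\Delta_y)\big[s^{-1-\la}Y(\xi)f(|\xi|^2)\big]=s^{-3-\la}Y(\xi)\,(\mc A_\ell(\la)f)(|\xi|^2),\\
\mc A_\ell(\la)=(2z\partial_z+\nu+1)(2z\partial_z+\nu+2)-4z\partial_z^2-2(d+2\ell)\partial_z .
\end{gather*}

\section{Semigroup theory}\label{S3}

By finite speed of propagation, the free wave flow in the variables \eqref{sim} is a strongly continuous semigroup $\mb S(\tau)$ on each $\mc H^j$, $j\ge1$. Its generator acts as $\mb L$, and its domain contains the smooth pairs. Let $\mb S_0(\tau)$ be the semigroup generated by $\mb L_0$.

\begin{lemma}\label{semigroup}
Let $j\ge m-1$. On $\mc H^j$ we have $\|\mb S(\tau)\|\lesssim_j e^{-\tau/2}$. The spectrum of $\mb L_0$ in $\{\Re\la\ge0\}$ is finite, its Riesz projection $\mb P$ has finite rank, and $\mb S_0(\tau)(1-\mb P)$ decays exponentially. The projections for different $j$ are restrictions of one another, and their common range consists of pairs in $C^\infty(\overline{\B^d})^2$.
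\end{lemma}

\begin{proof}
Note that $j\ge\frac{d-1}2$. Extend $\mb f\in\mc H^j$ boundedly to $\R^d$, and let $w$ be the free wave with these data at $s=1$. Its $H^j\times H^{j-1}(\R^d)$ norm is $O(\|\mb f\|_j)$ for $0\le s\le1$. The H\"older and Sobolev inequalities give $\|g\|_{L^2(\B^d_s)}\lesssim s^\sigma\|g\|_{H^\sigma}$ for $0\le\sigma<d/2$. For $|\beta|\le j$ take $\sigma=(\frac{d-1}2-|\beta|)_+$. Then
\[
\|\partial^\beta[s\,w(s,s\,\cdot)]\|_{L^2(\B^d)}\lesssim s^{1+|\beta|-d/2+\sigma}\|\mb f\|_j\le s^{1/2}\|\mb f\|_j .
\]
The second component is treated likewise with $\sigma=(\frac{d-3}2-|\beta|)_+$. As $\mb L'$ is compact, Theorem \ref{EN} gives the second assertion.

The resolvents on $\mc H^j$ and $\mc H^{j+1}$ are consistent wherever both exist, hence so are the projections. Since $\mc H^{j+1}$ is dense in $\mc H^j$ and the ranks are finite, the ranges coincide. The range therefore lies in every $\mc H^j$.
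\end{proof}

In particular, $\mc A_\ell(\la)$ is injective on $C^\infty[0,1]$ for $\Re\la\ge0$.

\section{ODE analysis}\label{S4}

Let $\Sigma_\ell$ be the set of $\la$ with $\Re\la\ge0$ for which
\begin{equation}\label{mode}
(\mc A_\ell(\la)-V)f=0
\end{equation}
has a nonzero solution $f\in C^\infty[0,1]$. We call $\la\in\Sigma_\ell$ \emph{degenerate} if, in addition, the equation $(\mc A_\ell(\la)-V)\tilde f=-\partial_\la\mc A_\ell(\la)f$ has a solution $\tilde f\in C^\infty[0,1]$.

For $k>0$ let $e^k_\theta(z)=(1+\theta z)^{-k}$, and define the cone of generalized Stieltjes functions
\[
\mc S_k=\Big\{\int_{[0,1/b]}e^k_\theta\,d\mu(\theta):\ \mu\text{ a finite positive measure}\Big\}.
\]
Its elements are holomorphic on $\C\setminus(-\infty,-b]$, and $f(0)$ is the mass of $\mu$. Note that $U\in\mc S_1$ and $V\in\mc S_2$. This section proves three results.

\begin{proposition}\label{high}
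For $\ell\ge2$ the set $\Sigma_\ell$ is empty.
\end{proposition}

\begin{proposition}\label{low}
For $\ell\in\{0,1\}$ the set $\Sigma_\ell$ has at most two elements, degenerate ones being counted twice.
\end{proposition}

\begin{proposition}\label{perron}
There are $\la^*>2$ and $h\in\mc S_{1+\la^*/2}$ with $h(0)=1$ and $(\mc A_0(\la^*)-V)h=0$. If $\la>\la^*$, $k=1+\la/2$ and $F\in\mc S_{k+2}$, then $(\mc A_0(\la)-V)f=F$ has a solution $f\in\mc S_k$.
\end{proposition}

\subsection{Preliminary transformations}
Put $\zeta=z/(b+z)$ and
\begin{gather*}
K_n=n+1+\tfrac\nu2,\qquad c_n=(K_n+3)(K_n-2),\\
M_n=bc_n+(2n+\ell+2)K_n-6,\qquad P_n=(n+1)(n+\ell+\tfrac d2).
\end{gather*}
For $\chi_n=(1-\zeta)^{K_0}\zeta^n$ we have $s^{-1-\nu}\chi_n=s\,q^n(s^2+q)^{-K_n}$ with $q=|y|^2/b$. Differentiating this expression gives
\[
\tfrac b4(\mc A_\ell(\la)-V)\chi_n=(1-\zeta)\big(-P_{n-1}\chi_{n-1}+M_n\chi_n-Bc_n\chi_{n+1}\big).
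\]
So the solutions of Eq.~\eqref{mode} that are analytic at $0$ are the multiples of $\sum a_n\chi_n$, where the polynomials $a_n(\la)$ are defined by
\begin{equation}\label{rec}
P_na_{n+1}=M_na_n-Bc_{n-1}a_{n-1},\qquad a_{-1}=0,\quad a_0=1 .
\end{equation}
The ratios $X_n=P_na_{n+1}/a_n$ satisfy
\begin{equation}\label{ric}
X_0=M_0,\qquad X_n=M_n-\frac{Bc_{n-1}P_{n-1}}{X_{n-1}},\qquad c_{n-1}=(K_n+2)(K_n-3).
\end{equation}

\begin{lemma}\label{limit}
Let $D\subset\C$ be an open disc. There are zero-free holomorphic functions $\Pi_n$ on $D$ such that $a_n/\Pi_n$ converges uniformly to a function $G$, and $G(\la)=0$ if and only if $\limsup|a_n(\la)|^{1/n}\le1$. The function $G$ vanishes on $\Sigma_\ell\cap D$, and to at least second order at degenerate points.
\end{lemma}

\begin{proof}
The maps $\rho\mapsto Bc_{n-1}/(M_n-P_n\rho)$ converge, uniformly in $\la\in D$, to $\rho\mapsto B/(B+1-\rho)$. The limit has the attracting fixed point $1$. For large $n$ these maps are thus uniform contractions of a small disc about $1$. Composing them backwards from $n=\infty$ gives holomorphic functions $\rho_n$, $n\ge n_0$, with
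\[
\rho_{n-1}=\frac{Bc_{n-1}}{M_n-P_n\rho_n},\qquad \rho_n\to1,\qquad \beta_n:=\frac{M_n}{P_n}-\rho_n\to B
\]
uniformly. By \eqref{rec}, $a_{n+1}-\rho_na_n=\beta_n(a_n-\rho_{n-1}a_{n-1})$. With $\Pi_n=\beta_{n_0+1}\cdots\beta_n$ we get $a_{n+1}-\rho_na_n=bG\Pi_n$ for some $G$ independent of $n$. Since $B>1$, this implies $a_n/\Pi_n\to G$ and the stated equivalence.

The finite singular points of Eq.~\eqref{mode} are $0$, $1$ and $-b$, and they are regular. By Frobenius theory, smooth solutions $f$ and $\tilde f$ are analytic at $0$ and $1$. They therefore continue to $\C\setminus(-\infty,-b]$, which contains the region $|\zeta|<1$. Hence $G=0$ on $\Sigma_\ell\cap D$.

At a degenerate point, $\tilde f$ differs from $\partial_\la\sum a_n\chi_n$ by a multiple of $f=\sum a_n\chi_n$. As $\partial_\la\chi_n=\frac12\log(1-\zeta)\chi_n$, it follows that $\limsup|a_n'|^{1/n}\le1$ as well. Cauchy's estimate gives $\Pi_n'/\Pi_n=O(n)$. Thus $G'=\lim(a_n/\Pi_n)'=0$.
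\end{proof}

\subsection{Proof of Proposition \ref{high}}
Let $\ell\ge2$ and $\Re\la\ge0$. Put $\eta=b/2\ge\frac16$ and $\kappa_n=n+1+\frac\ell2$, so that $\Re K_n\ge\kappa_n$. We claim that $t_n=X_n/(K_n-2)$ satisfies
\begin{equation}\label{halfplane}
\Re t_n\ge\Theta_n:=\frac{1+2\eta}{1+\eta}(\kappa_n+2+3\eta).
\end{equation}
Then $\liminf|a_{n+1}/a_n|\ge\frac{1+2\eta}{1+\eta}>1$, and Lemma \ref{limit} gives $\la\notin\Sigma_\ell$.

We have $t_0=b(K_0+3)+2\kappa_0+\frac{4\kappa_0-6}{K_0-2}$ and $\kappa_0\ge2$. Therefore
\[
\Re t_0-\Theta_0\ge\Big(2\eta+\frac1{1+\eta}\Big)\kappa_0-\frac{2+\eta}{1+\eta}>0 .
\]
If $K_0=2$, then $X_0=2$ and $c_0=0$, and we read $1/t_0=0$ below.

Now let $n\ge1$, and write $K=K_n$ and $\kappa=\kappa_n\in\{3,\frac72,4,\dots\}$. Eq.~\eqref{ric} reads
\[
t_n=b(K+3)+\kappa+\tfrac32+\big(\kappa-\tfrac32-w\big)\Omega,\qquad
\Omega=\frac{K+2}{K-2},\quad w=\frac{BP_{n-1}}{t_{n-1}} .
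\]
Since $\ell\ge2$, we have $P_{n-1}\le(\kappa-2)(\kappa+1+3\eta)$. By the induction hypothesis, $w$ lies in the closed disc with diameter $[0,(1+\eta)(\kappa-2)]$. The number $\Omega$ lies in the closed disc with diameter $[1,\frac{\kappa+2}{\kappa-2}]$, so $|\Omega|\le\kappa(\kappa^2-4)^{-1/2}\Re\Omega$. Consequently,
\[
\Re(w\Omega)\le(1+\eta)(\kappa-2)\frac{\Re\Omega+|\Omega|}2\le(1+\eta)\Big(\kappa-2+\frac{\theta}{\kappa+2}\Big)\Re\Omega,
\]
where we may take $\theta=1$ in general and $\theta=\frac78$ if $\kappa=3$.

The resulting lower bound for $\Re t_n-\Theta_n$ is affine in $\Re\Omega$, so it suffices to check the two endpoints. At $\Re\Omega=1$ it equals
\[
\frac{\eta^2\kappa+\eta}{1+\eta}+2\eta-\frac{(1+\eta)\theta}{\kappa+2}\ge2\eta-\frac{1+\eta}5>0 .
\]
At $\Re\Omega=\frac{\kappa+2}{\kappa-2}$, with $j=\kappa-2$, it equals
\[
\frac{\eta^2j^2-\eta j+2(1+\eta)-\theta(1+\eta)^2}{(1+\eta)j}.
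\]
For $j=1$ the numerator is $(\eta-3)^2/8$. For $j\ge\frac32$ it is $(j^2-1)\eta^2-j\eta+1$, which has discriminant $4-3j^2<0$. This proves \eqref{halfplane}. \qed

\subsection{Proof of Proposition \ref{low}}
Let $\ell\in\{0,1\}$, and regard all quantities as functions of $\nu$. Let $\mc P$ be the class of rational functions
\[
R(\nu)=A\nu+A'+\sum_j\frac{r_j}{\nu-\nu_j},\qquad A>0,\quad r_j<0,\quad A',\nu_j\in\R .
\]
The zeros of such an $R$ are real, $R'>0$ at each of them, and they interlace with the poles. Moreover, $-1/R$ is a sum of simple real poles with negative residues.

The function $\gamma(K)=K(K^2-4)/(K^2-1)$ satisfies $\gamma(K_n)\gamma(K_{n-1})=c_{n-1}$. So $R_n=X_n/\gamma(K_n)$ obeys
\begin{equation}\label{Rn}
R_n=\frac{M_n}{\gamma(K_n)}-\frac{BP_{n-1}}{R_{n-1}},
\end{equation}
without the last term if $n=0$. With $K=K_n$ and $N_n=2n+\ell+2$,
\begin{equation}\label{pf}
\frac{M_n}{\gamma(K)}=bK+b+N_n-\frac{3B}{2K}-\frac{3(N_n+3+2b)}{4(K+2)}+\frac{3(N_n-3)}{4(K-2)} .
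\end{equation}

\subsubsection*{Step 1: $R_n\in\mc P$ for all $n$}
This holds for $n=0$ because $N_0\le3$. Let $n\ge1$, and assume it for smaller indices. By \eqref{Rn} and \eqref{pf}, only the residue at $K_n=2$, that is at $\nu=2-2n$, can have the wrong sign. Let $x_j$ be the value of $X_{n-2+j}$ at this point, where $K_{n-2+j}=j$. The residue has the sign of $x_2$, so we must show that $x_2<0$.

Put $N=2n+\ell-2\ge\ell$ and $Q_j=4P_{n-2+j}=(N+2j-\ell)(N+2j+\ell+3b+2)$. For $n\ge5$,
\begin{equation}\label{chain}
\begin{gathered}
x_{-2}\le-2(N+2b-1),\qquad x_{-1}=-(N+6b+4)+\frac{BQ_{-2}}{x_{-2}},\qquad x_0=-6B+\frac{3BQ_{-1}}{2x_{-1}},\\
x_1=N-4B+\frac{3BQ_0}{2x_0},\qquad x_1x_2=(2N+2)x_1+BQ_1 .
\end{gathered}
\end{equation}
The equalities are \eqref{ric}. The inequality says $x_{-2}\le M_{n-4}$. It follows from \eqref{Rn}, because $\gamma(-2)=0<\gamma'(-2)$ and $-1/R_{n-5}$ has negative residues.

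Let $\bar x_j$ be the rational functions of $N$ that solve \eqref{chain} with equality. For $\ell=0$ one computes
\begin{gather*}
\bar x_{-1}=-\frac{(N+3b)((b+3)N+4b)}{2(N+2b-1)},\qquad \bar x_0=-\frac{3B(N+1)(N+4b+2)}{(b+3)N+4b},\\
(2N+2)\bar x_1+BQ_1=\frac{4b\,[\,bN(N+3b+1)+3B(2b+1)]}{N+4b+2}>0 .
\end{gather*}
For $\ell=1$ one computes
\begin{gather*}
\bar x_{-1}=-\frac{(N+3b+1)((b+3)N+3b-3)}{2(N+2b-1)},\qquad \bar x_0=-\frac{3B(N^2+(4b+2)N-3)}{(b+3)N+3b-3},\\
(2N+2)\bar x_1+BQ_1=\frac{4b^2N(N+1)(N+3b)}{N^2+(4b+2)N-3}>0 .
\end{gather*}
If $n\ge5$, then \eqref{chain} gives in turn $\bar x_{-1}\le x_{-1}<0$, $x_0\le\bar x_0<0$ and $x_1\ge\bar x_1$. If $n\le4$, the chain starts at $j=2-n$ with $X_0=M_0$. Since $Q_{1-n}=0$, we then have $x_j=\bar x_j$ for $j\ge2-n$. In both cases $x_1$ is finite and
\begin{equation}\label{x12}
x_1x_2>0 .
\end{equation}
Now $R_{n-1}$ vanishes at $K_{n-1}=1$, and its derivative with respect to $K_{n-1}$ there is $-\frac23x_1$. As $R_{n-1}\in\mc P$, we get $x_1<0$. Hence $x_2<0$.

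\subsubsection*{Step 2: the point $\nu=0$}
Here $c_1=0$, and $a_2>0$ by \eqref{x12} with $n=1$. Eq.~\eqref{rec} takes the form
\[
P_n(a_{n+1}-a_n)=Bc_{n-1}(a_n-a_{n-1})+\tfrac b2(n+1)a_n .
\]
So $0<a_2<a_3<\cdots$, and the ratio of successive differences has lower limit at least $B$. It follows that $R_n>0$ at $\nu=0$ for $n\ge2$, and that $G\ne0$ there.

\subsubsection*{Step 3: counting zeros}
By Step 1 and induction, $a_n$ has only real zeros. Let $Z_n$ be the number of those in $\nu>0$, with multiplicity. The quadratic $M_0$ is negative at $\nu=0$, so $Z_1=1$. For $n\ge1$, $Z_{n+1}-Z_n$ is the number of zeros minus the number of poles of $R_n$ in $\nu>0$. By interlacing this is at most $1$, and it is $0$ if $R_n(0)>0$. Hence $Z_n\le2$ for all $n$.

Apply Hurwitz's theorem on any disc containing $\nu=0$. The zeros of $G$ are real, and at most two of them, with multiplicity, lie in $\nu\ge0$. Lemma \ref{limit} finishes the proof. \qed

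\subsection{Proof of Proposition \ref{perron}}

\begin{lemma}\label{positive}
Let $\la\ge0$, $k=1+\la/2$ and $\mc A=\mc A_0(\la)$.
\begin{enumerate}
\item[(a)] $\mc S_{k_1}\mc S_{k_2}\subset\mc S_{k_1+k_2}$ for all $k_1,k_2>0$.
\item[(b)] For $F\in\mc S_{k+2}$ there is a unique $f=\mc A^{-1}F\in\mc S_k$ with $\mc Af=F$.
\item[(c)] For $f\in\mc S_k$ we have $(\la+1)(\la+2)f(0)\le(\mc Af)(0)\le(\la+1+\frac db)(\la+2)f(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the classical beta integral (Feynman's formula)
\begin{equation}\label{feyn}
e^{k_1}_{\theta_1}e^{k_2}_{\theta_2}=\frac{\Gamma(k_1+k_2)}{\Gamma(k_1)\Gamma(k_2)}\int_0^1\sigma^{k_1-1}(1-\sigma)^{k_2-1}e^{k_1+k_2}_{\sigma\theta_1+(1-\sigma)\theta_2}\,d\sigma .
\end{equation}
For (b), apply the wave operator to $s(s^2+\theta|y|^2)^{-k}$ and use $d=3b+4$. This gives
\begin{equation}\label{Ae}
\mc Ae^k_\theta=4k(k+1)(1+\theta)e^{k+2}_\theta-2k\,[\,3(1-b\theta)+\la\theta\,]\,e^{k+1}_\theta .
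\end{equation}
Since $\theta\partial_\theta e^{k+1}_\theta=(k+1)(e^{k+2}_\theta-e^{k+1}_\theta)$, Eq.~\eqref{Ae} implies
\[
\sigma^{k-\frac32}(1+\theta\sigma)^{\frac{d-1}2-k}\mc Ae^k_{\theta\sigma}
=4k\,\partial_\sigma\Big[\sigma^{k-\frac12}(1+\theta\sigma)^{\frac{d+1}2-k}e^{k+1}_{\theta\sigma}\Big].
\]
Integrating over $\sigma\in[0,1]$, we find $\mc AE_\theta=e^{k+1}_\theta$ for
\[
E_\theta=\frac1{4k}\int_0^1\sigma^{k-\frac32}\frac{(1+\theta\sigma)^{\frac{d-1}2-k}}{(1+\theta)^{\frac{d+1}2-k}}\,e^k_{\theta\sigma}\,d\sigma\in\mc S_k .
\]
Inserting this into \eqref{Ae} yields
\begin{equation}\label{inverse}
\mc A^{-1}e^{k+2}_\theta=\frac{e^k_\theta+2k\,[\,3(1-b\theta)+\la\theta\,]\,E_\theta}{4k(k+1)(1+\theta)} .
\end{equation}
The bracket is nonnegative because $\theta\le1/b$. Integration in $\theta$ gives existence, and uniqueness was noted after Lemma \ref{semigroup}.

Part (c) follows from $(\mc Af)(0)=(\la+1)(\la+2)f(0)-2df'(0)$ and $0\le-f'(0)\le kf(0)/b$.
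\end{proof}

We now argue in the spirit of the Krein--Rutman theorem. The map $\mc T_\la f=\mc A_0(\la)^{-1}(Vf)$ preserves $\mc S_k$. Put
\[
J_n(\la)=\max_{0\le\theta\le1/b}(\mc T_\la^ne^k_\theta)(0).
\]
By \eqref{feyn} and \eqref{inverse}, $(\mc T^n_\la e^k_\theta)(0)$ is continuous in $(\la,\theta)$, and $(\mc T_\la^nf)(0)\le J_n(\la)f(0)$ on $\mc S_k$. So $J_n$ is continuous in $\la$ and submultiplicative in $n$.

Let $I$ be the relatively open set of $\la\ge2$ with $J_n(\la)<1$ for some $n$. For $\la\in I$ and $f\in\mc S_k$, the series $\sum_n\mc T_\la^nf$ converges to an element of $\mc S_k$. Since $V(0)=24B/b$, Lemma \ref{positive}(c) gives
\[
\frac{24B}{(\la+2)(b\la+4B)}\,f(0)\le(\mc T_\la f)(0)\le\frac{24B}{b(\la+1)(\la+2)}\,f(0).
\]
Thus $I$ contains all large $\la$ and no $\la$ near $2$. Define $\la^*=\max([2,\infty)\setminus I)>2$. For $\la>\la^*$, the function $f=\sum_n\mc T^n_\la\mc A_0(\la)^{-1}F$ proves the second assertion of the proposition.

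For $\la>\la^*$ let $f_{\la,\theta}=\sum_n\mc T_\la^ne^k_\theta$. Suppose that $f_{\la,\theta}(0)\le C$ for all $\theta$ as $\la\downarrow\la^*$. By Fatou's lemma, $\sum_n(\mc T_{\la^*}^nf)(0)\le Cf(0)$ on the cone. In particular $(\mc T^n_{\la^*}f)(0)\le C(\mc T^j_{\la^*}f)(0)$ for $j\le n$. Summing over $j$ gives $(n+1)J_n(\la^*)\le C^2$, which contradicts $\la^*\notin I$.

Hence $f_{\la,\theta}(0)\to\infty$ along some sequence $(\la,\theta)$ with $\la\downarrow\la^*$. Probability measures on $[0,1/b]$ are weakly compact. So a subsequence of $f_{\la,\theta}/f_{\la,\theta}(0)$ converges locally uniformly on $\C\setminus(-\infty,-b]$ to some $h\in\mc S_{1+\la^*/2}$ with $h(0)=1$. Dividing the identity $(\mc A_0(\la)-V)f_{\la,\theta}=\mc A_0(\la)e^k_\theta$ by $f_{\la,\theta}(0)$, we obtain $(\mc A_0(\la^*)-V)h=0$. \qed

\section{The spectrum of $\mb L_0$ and growth bounds for $\mb S_0(\tau)$}\label{S5}

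We define $\mb h(\xi)=\big(h(|\xi|^2),\,(\la^*+1+\xi\cdot\nabla)h(|\xi|^2)\big)$ for $\xi\in\R^d$.

\begin{proposition}\label{spectrum}
The space $\rg\mb P$ has a basis of $2d+2$ eigenfunctions. These are $\mb h$, with eigenvalue $\la^*$, the modes given by $\partial_su^*$ and $\partial_{y^j}u^*$, with eigenvalue $1$, and the modes given by $(s\partial_{y^j}+y^j\partial_s)u^*$, with eigenvalue $0$. Let $\mb H$ be the Riesz projection onto the span of $\mb h$. There is $\omega\in(0,\frac12)$ such that, on $\mc H^{m-1}$ and on $\mc H^m$, for $\tau\ge0$,
\begin{equation}\label{growth}
\|\mb S_0(\tau)(1-\mb P)\|\lesssim e^{-\omega\tau},\qquad
\|\mb S_0(-\tau)\mb P\|\lesssim1,\qquad
\|e^{-\la^*\tau}\mb S_0(\tau)-\mb H\|\lesssim e^{-\tau}.
\end{equation}
Here $\mb S_0(-\tau)$ denotes the inverse of $\mb S_0(\tau)$ on $\rg\mb P$.
\end{proposition}

\begin{proof}
The listed modes are nonzero and show that $\{1,\la^*\}\subset\Sigma_0$ and $\{0,1\}\subset\Sigma_1$. By Proposition \ref{low} these inclusions are equalities and no point is degenerate. By Proposition \ref{high} the other $\Sigma_\ell$ are empty.

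An eigenfunction $\mb f\in\rg\mb P$ is smooth and is determined by $f_1$. The coefficient of $f_1$ along a spherical harmonic of degree $\ell$ has the form $|\xi|^\ell f(|\xi|^2)$, where $f\in C^\infty[0,1]$ solves Eq.~\eqref{mode}. Such an $f$ is unique up to a factor, so $\mb f$ is a combination of the listed modes. The same projection applied to a Jordan chain would produce a degenerate point. So there is no Jordan chain, and \eqref{growth} follows from Lemma \ref{semigroup} and $\la^*>2$.
\end{proof}

\section{The unstable manifold}\label{S6}

From now on $\la=\la^*$ and $k_n=1+n\la/2$. Set $f_0=U$ and $f_1=h$. For $n\ge2$ we define $f_n\in\mc S_{k_n}$ recursively by
\begin{equation}\label{fn}
(\mc A_0(n\la)-V)f_n=F_n:=\sum_{\substack{i+j+l=n\\ i,j,l<n}}f_if_jf_l .
\end{equation}
This is possible by Proposition \ref{perron}, since $F_n\in\mc S_{k_n+2}$ by Lemma \ref{positive}(a). Let $\mu_n$ be the measure of $f_n$, and let $g_n=f_n(0)$ be its mass. The series
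\begin{equation}\label{series}
u^\pm(s,y)=\sum_{n\ge0}(\pm1)^ns^{-1-n\la}f_n\Big(\frac{|y|^2}{s^2}\Big)=s\sum_{n\ge0}(\pm1)^n\int(s^2+\theta|y|^2)^{-k_n}d\mu_n(\theta)
\end{equation}
solve Eq.~\eqref{NLW} term by term.

\subsection{Proof of Proposition \ref{plus}}
Lemma \ref{positive}(c) gives inequalities that involve only the numbers $g_n\ge0$:
\begin{equation}\label{gn}
(n\la+1)(n\la+2)g_n\le\sum_{i+j+l=n}g_ig_jg_l\le\big(n\la+1+\tfrac db\big)(n\la+2)g_n,\qquad n\ge0.
\end{equation}

\subsubsection*{Step 1: convergence}
For $n\ge2$ the middle term of \eqref{gn} is $3g_0^2g_n+F_n(0)$. Hence $g_n\le F_n(0)$ for large $n$, and $g_n\le CF_n(0)$ for all $n\ge2$. So $\sum_{n\ge1}g_nX^n$ is majorized by the analytic solution $\mc G(X)$ of
\begin{equation}\label{major}
\mc G=X+C(3g_0\mc G^2+\mc G^3),\qquad \mc G(0)=0 .
\end{equation}
There is thus a least $s_+\in[0,\infty)$ such that $g(s)=\sum g_ns^{-1-n\la}$ converges for all $s>s_+$.

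For complex $(s,y)$, read $|y|^2$ as $y\cdot y$ in \eqref{series}. If $\Re s>0$ and $\sigma^2:=\Re(s^2)-|\Im y|^2/b>s_+^2$, then $\Re(s^2+\theta\,y\cdot y)\ge\sigma^2$. On this open set the series converge locally uniformly to holomorphic solutions, and
\begin{equation}\label{upper}
|u^\pm(s,y)|\le|s|\,g(\sigma)/\sigma .
\end{equation}
The set contains $(s_+,\infty)\times\R^d$, and \eqref{ancient} follows from \eqref{series} and Cauchy's estimates. For real arguments, positivity of the $\mu_n$ also gives
\begin{equation}\label{lower}
u^+(s,y)\ge s\,g(\tilde\sigma)/\tilde\sigma,\qquad \tilde\sigma^2=s^2+|y|^2/b .
\end{equation}

\subsubsection*{Step 2: $s_+>0$}
Multiply \eqref{gn} by $s^{-3-n\la}$ and sum. For $s>s_+$ this yields
\begin{equation}\label{odeineq}
g''\le g^3\le g''+\frac db\,\frac{g-sg'}{s^2}\le\Big(1+\frac db\Big)g'' .
\end{equation}
Multiplying by $-g'>0$ and integrating over $(s,\infty)$, we get
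\begin{equation}\label{slope}
\big(2+\tfrac{2d}b\big)^{-1/2}\le(1/g)'\le2^{-1/2}.
\end{equation}
Thus $g(s)\lesssim(s-s_+)^{-1}$. Since $g(s)\ge s^{-1-\la}$, this forces $s_+>0$.

\subsubsection*{Step 3: $g(s)\to\infty$ as $s\downarrow s_+$}
By \eqref{gn} and positivity, every partial sum $\tilde g$ of $g$ satisfies $\tilde g''\le\tilde g^3$ on all of $(0,\infty)$. As before, $(1/\tilde g)'\le2^{-1/2}$. If $g$ were bounded by $C$, we would have
\[
1/\tilde g(s)\ge1/C-(s_+-s)/\sqrt2,\qquad 0<s<s_+,
\]
for all partial sums. The series would then converge below $s_+$, contrary to the definition of $s_+$.

\subsubsection*{Step 4: the profile}
Termwise, $g\le s|g'|$. By \eqref{slope} and $s_+>0$, the error term in \eqref{odeineq} therefore satisfies $(g-sg')/s^2\lesssim g^2$. Integrating again gives $g'^2\ge\frac12g^4-O(g^3)$. By Step 3 and \eqref{slope}, $(1/g)'\to2^{-1/2}$, that is,
\[
g(s)\sim\frac{\sqrt2}{s-s_+}\qquad\text{as }s\downarrow s_+ .
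\]
At the point $(s_++\eta s,\eta y)$ we have $\sigma=s_++\eta\Re s+O(\eta^2)$, and for real arguments $\tilde\sigma=s_++\eta s+O(\eta^2)$. By \eqref{upper}, the functions in \eqref{odelimit} are locally bounded on $\{\Re s>0\}\times\C^d$ as $\eta\downarrow0$. By \eqref{upper} and \eqref{lower}, they converge to $\sqrt2/s$ at real points. Vitali's theorem gives \eqref{odelimit}. \qed

\subsection{Proof of Proposition \ref{minus}}
In this proof constants are independent of $d$. We write $u^-=v(s,q)$ with $q=|y|^2/b$. The same scaling was used for the mode equation in \cite{GMS}. Eq.~\eqref{NLW} becomes
\begin{equation}\label{largeD}
v_{ss}=6v_q+\tfrac4b(qv_{qq}+2v_q)+v^3 .
\end{equation}
For $b=\infty$ this is a cubic heat equation. It has the known rational solution (see \cite{CM})
\[
v_\infty(s,q)=\frac{\sqrt8\,s}{s^2+q+8^{-1/2}} .
\]

\subsubsection*{Step 1: convergence for large $s$}
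Let $b\ge5$, so that $3g_0^2=24B/b<29$. Then \eqref{gn} gives $2<\la<4$ and $g_n\le F_n(0)$ for $n\ge2$. By \eqref{major}, $g_n\le C^{n+1}$.

Along any sequence $b\to\infty$ we may pass to a subsequence with $\la\to\la_\infty\ge2$ and $f_n(b\,\cdot)\to\varphi_n$ locally uniformly in the unit disc. The $\varphi_n$ solve \eqref{fn} with $\mc A_0(n\la)$ replaced by
\[
(2z\partial_z+\nu+1)(2z\partial_z+\nu+2)-6\partial_z,\qquad\nu=n\la_\infty,
\]
and with $\varphi_0=\sqrt8/(1+z)$ in place of $U$. For the homogeneous limit equation, the recurrence \eqref{rec} becomes
\[
\tfrac32(j+1)a_{j+1}=c_ja_j-c_{j-1}a_{j-1}.
\]
If $\nu>2$, then $c_j>6j$, and induction gives $3(j+1)a_{j+1}\ge c_ja_j>0$. The series diverges, so there is no nonzero solution analytic at $0$.

Since $\varphi_1(0)=1$, it follows that $\la_\infty=2$ and that all $\varphi_n$ are uniquely determined. The expansion of $v_\infty$ has the form \eqref{series} with profiles $8^{(1-n)/2}(1+z)^{-n-1}$, so these are the $\varphi_n$. Hence there is a fixed large $s_1$ such that
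\[
(v,v_s)(s_1,\cdot)\to(v_\infty,\partial_sv_\infty)(s_1,\cdot)\quad\text{uniformly on }\{q\in\C:|q|\le1\}\text{ as }b\to\infty .
\]

\subsubsection*{Step 2: continuation}
We solve Eq.~\eqref{largeD} for $-1\le s\le s_1$, with the data of $v$ at $s_1$, by a Cauchy--Kovalevskaya argument. We seek the solution as $v_\infty+w$ with $w=\sum w_n(s)q^n$. Then
\[
w_n''=(n+1)\Big(6+\frac{4(n+2)}b\Big)w_{n+1}+\Big[(v_\infty+w)^3-v_\infty^3+\tfrac4b(q\partial_q^2+2\partial_q)v_\infty\Big]_n,
\]
where $[\,\cdot\,]_n$ is the $n$th Taylor coefficient. Truncate this system at any order, and put
\[
E(s)=\sum_n\varrho(s)^n\big((n+1)|w_n|+|w_n'|\big),\qquad \varrho(s)=\tfrac14e^{s-s_1}.
\]
The weighted $\ell^1$ norm is submultiplicative, and $v_\infty$ is holomorphic for $|q|<8^{-1/2}$. Therefore, almost everywhere,
\[
-E'\le\Big(\frac4{b\varrho}-1\Big)\sum_n n(n+1)\varrho^n|w_n|+C\Big(E+E^3+\frac1b\Big).
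\]
For large $b$ the first term is nonpositive, and $E(s_1)\to0$ by Step 1. Gronwall's inequality gives $E\le1$ on $[-1,s_1]$, uniformly in the order of truncation.

By compactness, a subsequence of the truncations converges to a solution that is holomorphic in $|q|<\varrho(-1)$. By the equation it is smooth in $s$. We obtain a smooth solution of Eq.~\eqref{NLW} on $\{-1\le s\le s_1,\ |y|^2<b\varrho(-1)\}$. For large $b$ this set contains $\{|y|\le s\le s_1\}$, and by uniqueness in the cone the solution continues $u^-$. \qed

\section{Nonlinear perturbation theory}\label{S7}

\subsection{The initial data operator}
Let $\delta>0$ be small, and let $\|\mb v\|_{\mc Y}\le\delta$ and $|r|\le\delta$, where $r=(\alpha,p-p_0)\in\R^{2d+2}$. By Lemma \ref{local}, the solution $u$ with data $u^*_{p_0}[0]+\mb v+\alpha\mb h$ is smooth on $\{0\le t\le\frac34,\ |x|\le2-t\}$. This set contains the part of $\mc C_{T,x_0}$ where $s\ge\frac12$.

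We apply \eqref{sim} to $u\circ\Lambda_p^{-1}$ and shift $\tau$ so that $s=\frac12e^{-\tau}$. Let $\mb U(\mb v,r)=\Phi(0)$ be the resulting datum for Eq.~\eqref{evol}. Since the symmetries act on the data, the operator $\mb L_0$ does not depend on $p$.

\begin{lemma}\label{U}
We have $\mb U(\mb v,r)=\mb Er+\mb R(\mb v,r)$, where $\mb E$ is an isomorphism from $\R^{2d+2}$ onto the real elements of $\rg\mb P$, and
\[
\|\mb R(\mb v,r)\|\lesssim\|\mb v\|_{\mc Y}+|r|^2,\qquad
\|\mb R(\mb v,r)-\mb R(\mb v',r')\|_{m-1}\lesssim\|\mb v-\mb v'\|_{\mc Y}+\delta|r-r'| .
\]
Moreover, $\partial_\alpha\mb U=2^\la\mb h+O(\delta)$ and $\partial_\alpha^2\mb U=O(1)$ in $\mc H^m$.
\end{lemma}

\begin{proof}
Write $u=u^*_{p_0}+\alpha\phi+\tilde u$, where $\phi=(1-t)^{-1-\la}h(|x|^2/(1-t)^2)$ solves the linearized equation with data $\mb h$. The first two terms contribute a smooth function of $r$ that vanishes at $r=0$. Its partial derivatives there are nonzero multiples of the eigenfunctions in Proposition \ref{spectrum}, and the one in $\alpha$ is $2^\la\mb h$. They define $\mb E$.

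By Lemma \ref{local}, the derivatives of $\tilde u$ up to order $m$ are $O(\|\mb v\|_{\mc Y}+\alpha^2)$ in $L^2$ on the hyperplanes $s=\frac12$. Their Lipschitz constants are $O(1)$ in $\mb v$ and $O(\delta)$ in $\alpha$, and their second derivatives in $\alpha$ are bounded. Differentiating $\tilde u\circ\Lambda_p^{-1}$ in $p$ costs one derivative, which accounts for the norm $\|\cdot\|_{m-1}$.
\end{proof}

\subsection{The stable manifold}
We use the Lyapunov--Perron method and, as in \cite{Ost}, adjust all parameters at once.

\begin{proposition}\label{stable}
Let $\delta$ be small and $\|\mb v\|_{\mc Y}\le\delta^2$. There is $r(\mb v)=(\alpha_*,p-p_0)$ with $|r(\mb v)|\le\delta$, Lipschitz in $\mb v$ and zero for $\mb v=0$, such that Eq.~\eqref{evol} has a global mild solution $\Phi_*$ with $\Phi_*(0)=\mb U(\mb v,r(\mb v))$ and $\|\Phi_*(\tau)\|\le\delta e^{-\omega\tau}$.
\end{proposition}

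\begin{proof}
Consider real pairs $(\Phi,r)$ with $\Phi\in C([0,\infty),\mc H^{m-1})$, $\|\Phi(\tau)\|\le\delta e^{-\omega\tau}$ and $|r|\le\delta$. By weak compactness of balls in $\mc H^m$, they form a complete metric space under the norm $\sup_\tau e^{\omega\tau}\|\Phi(\tau)\|_{m-1}+|r|$. Map $(\Phi,r)$ to $(\hat\Phi,\hat r)$, where
\begin{align*}
\hat\Phi(\tau)&=\mb S_0(\tau)(1-\mb P)\mb R(\mb v,r)+\int_0^\tau\mb S_0(\tau-\sigma)(1-\mb P)\mb N(\Phi(\sigma))\,d\sigma\\
&\qquad-\int_\tau^\infty\mb S_0(\tau-\sigma)\mb P\mb N(\Phi(\sigma))\,d\sigma,\\
\mb E\hat r&=-\mb P\mb R(\mb v,r)-\int_0^\infty\mb S_0(-\sigma)\mb P\mb N(\Phi(\sigma))\,d\sigma .
\end{align*}
By \eqref{Nest}, \eqref{growth} and Lemma \ref{U}, we have $e^{\omega\tau}\|\hat\Phi(\tau)\|+|\hat r|\lesssim\delta^2$. The same estimates show that the map has Lipschitz constant $O(\delta)$ in $(\Phi,r)$ and $O(1)$ in $\mb v$.

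So there is a unique fixed point. It is Lipschitz in $\mb v$ and vanishes for $\mb v=0$. Its first component is continuous in $\mc H^m$, satisfies Duhamel's formula for Eq.~\eqref{evol}, and has initial value $\mb Er+\mb R(\mb v,r)$.
\end{proof}

\subsection{Leaving the stable manifold}
Keep $p=p(\mb v)$ fixed, and let $u$ have data \eqref{data} with $\alpha=\alpha_*+\ve$. Let $\pm$ be the sign of $\ve$.

\begin{proposition}\label{shadow}
There is $c_0(\mb v)=1+O(\delta)$ with the following property. Put $\varrho=c_0|\ve|^{1/\la}$ and
\[
u_\ve(s,y)=\varrho\,(u\circ\Lambda_p^{-1})(\varrho s,\varrho y).
\]
Let $s_1>s_+$. If $|\ve|$ is small enough, independently of $\mb v$, then $u_\ve$ exists, is smooth and satisfies $|u_\ve|\lesssim_{s_1}1/s$ on $\{|y|\le s,\ s_1\le s\le\frac1{2\varrho}\}$. As $\ve\to0^\pm$, its Cauchy data at $s_1$ converge to those of $u^\pm$ in $H^m\times H^{m-1}(\B^d_{s_1})$, uniformly in $\mb v$.
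\end{proposition}

\begin{proof}
Let $\Phi_\ve$ be the solution of Eq.~\eqref{evol} that belongs to $u$. Let $W$ solve
\[
\partial_\tau W=\big(\mb L_0+\mb N'(\Phi_*)\big)W,\qquad W(0)=\partial_\alpha\mb U(\mb v,r(\mb v))=2^\la\mb h+O(\delta).
\]
We have $\|\mb N'(\Phi_*(\tau))\|\lesssim\delta e^{-\omega\tau}$. By Gronwall's inequality, the evolution operator of this equation from time $\sigma$ to time $\tau$ is $O(e^{\la(\tau-\sigma)})$. Duhamel's formula and the last bound in \eqref{growth} then give
\[
e^{-\la\tau}W(\tau)=c_1\mb h+O(e^{-\omega\tau}),\qquad c_1=c_1(\mb v)=2^\la+O(\delta)>0 .
\]
The remainder $\Phi_\ve-\Phi_*-\ve W$ solves the same linear equation with data $O(\ve^2)$ and source $O(\|\Phi_\ve-\Phi_*\|^2)$. A continuity argument shows that it is $O(\ve^2e^{2\la\tau})$ as long as $|\ve|e^{\la\tau}$ stays below a small constant.

Define $\tau_\ve$ by $c_1|\ve|e^{\la\tau_\ve}=1$, and set $\varrho=\frac12e^{-\tau_\ve}$. Thus $c_0=\frac12c_1^{1/\la}$. Put
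\[
Z=\Psi^\pm-\Psi^*,\qquad D(\sigma)=\Phi_\ve(\tau_\ve+\sigma)-Z(\sigma),\qquad A=\frac{\omega\tau_\ve}{2\la+\omega}.
\]
Then $A\to\infty$ as $\ve\to0$, and $e^{-\omega(\tau_\ve-A)}=e^{-2\la A}$. The preceding estimates and \eqref{ancient} yield $\|D(-A)\|\lesssim e^{-2\la A}$.

For $\sigma\le-\log s_1$ we have $\|Z(\sigma)\|\lesssim_{s_1}e^{\la\sigma}$. As long as $\|D(\sigma)\|\le e^{\la\sigma}$, Eq.~\eqref{Nest} gives $\|\mb N(Z+D)-\mb N(Z)\|\lesssim_{s_1}e^{\la\sigma}\|D\|$. The factor $e^{\la\sigma}$ is integrable at $-\infty$, so Gronwall's inequality implies
\[
\|D(\sigma)\|\lesssim_{s_1}e^{\la(\sigma+A)}\|D(-A)\|\lesssim e^{-\la A}e^{\la\sigma}.
\]
For small $|\ve|$ this closes the bootstrap on $[-A,-\log s_1]$. The orbit of $u_\ve$ is $\Psi^\pm+D$, which gives the convergence. Since $\Phi_\ve$ is bounded in $\mc H^m$ up to time $\tau_\ve-\log s_1$, Sobolev embedding gives the pointwise bound. Smoothness follows from Lemma \ref{local}.
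\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $\alpha_*$ and $p$ from Proposition \ref{stable}. It suffices to prove \eqref{conv} in the coordinates $(s,y)$. Indeed, the comparison solutions are homogeneous of degree $-1$ about the vertex. After rescaling to unit size, each slice $t=\mathrm{const}$ near the vertex is a hyperplane of slope $O(\delta)$ in a fixed truncated cone, and Lemma \ref{local} transfers the estimate. Part (i) now follows from Proposition \ref{stable}.

For (ii), let $\ve>0$. By \eqref{odelimit}, for small $\eta\in(0,s_+/2)$ the Cauchy data of $\eta u^+(s_++\eta s,\eta y)$ at $s=1$ are as close in $\mc Y$ to those of $\sqrt2/s$ as we wish. Apply Proposition \ref{shadow} with $s_1=s_++\eta$. The same closeness then holds for $\eta u_\ve(s_++\eta s,\eta y)$ when $\ve\le\ve_0(\eta)$. Multiply the difference of the data by a cutoff supported in $\B^d_2$ and equal to $1$ on $\B^d_{3/2}$.

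Theorem \ref{Ost} and finite speed of propagation show that $u_\ve$ blows up via a boosted ODE solution at a point $(s_\ve,0)$ with $|s_\ve-s_+|\le\eta/2$. This point is interior to the cone $|y|\le s$. The part of its backward cone with $s\ge s_1$ lies in the region where smoothness is already known. Fixing one $\eta$ proves the first claim of (ii), uniformly in $\mb v$.

The point $(s_\ve,0)$ is the earliest point of the axis $y=0$ at which $u_\ve$ becomes unbounded, so it does not depend on $\eta$. Letting $\eta\to0$ shows that $s_\ve\to s_+$. Finally, $T-T'=\gamma_a\varrho s_\ve$, where $\gamma_a$ is the Lorentz factor of $\Lambda_p$. This is the scaling law, with $c(\mb v)=\gamma_ac_0s_+$.

For (iii), let $\ve<0$ and $d\ge d_0$, and fix $s_1>s_+$. By Proposition \ref{minus} we may apply Lemma \ref{local} to $u^-$ on $\{|y|\le s\le s_1\}$. Together with Proposition \ref{shadow}, this shows that $u_\ve$ is smooth there for small $|\ve|$ and converges uniformly to $u^-\not\equiv0$. For $s\ge s_1$ we have $|u_\ve|\lesssim1/s$. Hence $u$ is smooth on $\overline{\mc C_{T,x_0}}$, and $\max|u|\simeq\varrho^{-1}\simeq|\ve|^{-1/\la}$.

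It remains to choose $\delta_0\le\delta^2$ below the two smallness thresholds for $|\ve|$. \qed

\appendix
\section{Relevant results}\label{App}

The first statement is the standard local theory. It follows from the energy inequality in cones and the algebra property of $H^m$; see \cite{Sog}.

\begin{lemma}\label{local}
Let $\mc K$ be a compact backward light cone, possibly truncated. Solutions of Eq.~\eqref{NLW} of class $H^m\times H^{m-1}$ on $\mc K$ are unique, and they are smooth if their data are smooth. Let $w\in C^\infty(\mc K)$ be a solution. If its data are changed by a smooth $\mb f$ that is small in $H^m\times H^{m-1}$, the new solution $u_{\mb f}$ exists and is smooth on $\mc K$, and $\|u_{\mb f}-w\|_{L^\infty(\mc K)}\lesssim\|\mb f\|_{H^m\times H^{m-1}}$. If $\Sigma$ is the intersection of $\mc K$ with a hyperplane of slope at most $\frac12$, then the maps $\mb f\mapsto\partial^\beta_{t,x}u_{\mb f}|_\Sigma\in L^2(\Sigma)$, $|\beta|\le m$, have bounded first and second derivatives, uniformly in $\Sigma$.
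\end{lemma}

\begin{theorem}[{\cite[Proposition IV.2.12 and Theorem V.3.1]{EN}}]\label{EN}
Let $L$ generate an exponentially decaying strongly continuous semigroup, and let $L'$ be compact. Then the spectrum of $L+L'$ in $\{\Re\la\ge0\}$ consists of finitely many isolated eigenvalues of finite algebraic multiplicity. The semigroup generated by $L+L'$ decays exponentially on the kernel of their Riesz projection.
\end{theorem}

The last statement is \cite[Theorem 1.1]{Ost} with $p=3$, $R=1$, $k=m$ and $\ve=\frac12$.

\begin{theorem}[Ostermann]\label{Ost}
Let $\mb f$ be smooth, real and sufficiently small in $H^m\times H^{m-1}(\R^d)$. Then there are $T$ and $\beta$ with $|T-1|\le\frac12$ and $|\beta|\le\frac12$ such that the solution of Eq.~\eqref{NLW} with $u[0]=(\sqrt2,\sqrt2)+\mb f$ blows up at $(T,0)$ via $u^{\rm ode}_{T,0,\beta}$, with exponent $\frac12$ in \eqref{conv}.
\end{theorem}

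\end{document}
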